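\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Deligne's central extensions are quasidiagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A countable group is MF if its elements are separated by finite-dimensional approximate representations in the operator norm. Deligne showed that the preimage of $\mathrm{Sp}_{2d}(\mathbb{Z})$, $d \geq 2$, in the universal cover of $\mathrm{Sp}_{2d}(\mathbb{R})$ is not residually finite, and these Kazhdan groups have been standard candidates for groups without matrix approximations. We prove that they are MF, and in fact quasidiagonal. More generally, a central extension of an exact MF group by a torsion-free group is MF. The same holds for quasidiagonality and for the MF property of the reduced C$^*$-algebra. Consequently, every countable torsion-free subgroup of a connected Lie group is MF. The approximations are obtained by perturbing approximations of the quotient group inside the trace-kernel ideal.
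\end{abstract}
\maketitle

\section{Introduction}

Given positive integers $k(n)$, consider the C$^*$-algebra
\begin{equation}\label{eqn:Corona}
\mathcal{M} = \prod_n \mathbb{M}_{k(n)} \Big/ \bigoplus_n \mathbb{M}_{k(n)}.
\end{equation}
A separable C$^*$-algebra is \emph{MF} if it embeds in an algebra of this form \cite{BK}. It is \emph{quasidiagonal} if some such embedding has a completely positive, contractive lift to $\prod_n \mathbb{M}_{k(n)}$. For unital algebras, the embedding and the lift may be taken to be unital. The corresponding notions for groups were introduced in \cite{CDE} and \cite{Dadarlat}.

\begin{definition}
Let $G$ be a countable group.
\begin{enumerate}
\item $G$ is \emph{MF} if it embeds in the unitary group of a unital MF algebra.
\item $G$ is \emph{quasidiagonal} if it embeds in the unitary group of a unital quasidiagonal C$^*$-algebra.
\end{enumerate}
\end{definition}

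Quasidiagonal groups are MF. Another strengthening of (1) asks that $\mathrm{C}^*_r(G)$ be MF, that is, that $G$ have approximate representations converging strongly to the regular representation $\lambda_G$.

Residually finite groups are quasidiagonal, and so are amenable groups by the theorem of Tikuisis, White, and Winter \cite{TWW}. Shulman has shown that many amalgamated free products are MF \cite{Shulman}. The reduced C$^*$-algebra is MF for free groups \cite{HT}, for right-angled Artin groups \cite{MT}, and for various doubles and graph products \cite{GKMP}. On the other hand, it was recently discovered that there are groups which are not MF (see \cite{Eckhardt}) and groups which are not hyperlinear (see \cite{ALT}).

Some of the best known test cases for approximation problems come from a theorem of Deligne \cite{Deligne}. For $d \geq 2$, let $\Gamma_d$ be the preimage of $\Sp_{2d}(\mathbb{Z})$ in the universal cover of $\Sp_{2d}(\mathbb{R})$, so that there is a central extension
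\[ 1 \longrightarrow \mathbb{Z} \longrightarrow \Gamma_d \longrightarrow \Sp_{2d}(\mathbb{Z}) \longrightarrow 1. \]
The group $\Gamma_d$ is finitely presented and has property (T) (see \cite[Section 1.7]{BHV}). Deligne proved that each of its finite index subgroups contains $2\mathbb{Z}$. By Malcev's theorem, every finite-dimensional representation of $\Gamma_d$ is therefore trivial on $2\mathbb{Z}$. Extensions of this kind and their $p$-adic analogues underlie the examples of groups which are not approximable in the Frobenius norm or in other Schatten norms (see \cite{DGLT, LO, BLSW}), and their hyperlinearity is tied to the stability of the quotient \cite{Dogon}. To our knowledge, it has remained open whether $\Gamma_d$ is approximable in the operator norm. We show that it is, as a consequence of a general permanence result.

\begin{theorem}\label{thm:Main}
Let $Z$ be a torsion-free central subgroup of a countable group $G$, and suppose $G/Z$ is exact.
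\begin{enumerate}
\item If $G/Z$ is MF, then $G$ is MF.
\item If $G/Z$ is quasidiagonal, then $G$ is quasidiagonal.
\item If $\mathrm{C}^*_r(G/Z)$ is MF, then $\mathrm{C}^*_r(G)$ is MF.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Lie}
Deligne's groups $\Gamma_d$ are quasidiagonal, and hence MF. Moreover, if $L$ is a connected Lie group, then
\begin{enumerate}
\item every countable torsion-free subgroup of $L$ is MF, and is quasidiagonal if it is finitely generated;
\item every discrete subgroup of $L$ is MF modulo a finite central subgroup.
\end{enumerate}
\end{corollary}

In particular, a finitely presented Kazhdan group can be MF without being residually finite. This answers the operator norm version of a question posed for sofic groups in \cite[Open Problem 6.1]{AT}. It also contrasts with Kirchberg's theorem that Kazhdan groups with the factorization property are residually finite \cite{Kirchberg}. Our results say nothing about finite central extensions, or about soficity or hyperlinearity of $\Gamma_d$, and we do not know whether exactness can be omitted from Theorem \ref{thm:Main}.

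Kirchberg's work puts a constraint on any proof. Every amenable trace on the full C$^*$-algebra of a Kazhdan group is a limit of traces of finite-dimensional representations (see \cite[Section 6.4]{BO}). Thus $\Gamma_d$ does not embed in the unitary group of a C$^*$-algebra with a faithful amenable trace, and quasidiagonality theorems which start from such a trace do not apply. In a quasidiagonal approximation of $\Gamma_d$, the subgroup $2\mathbb{Z}$ has to be trivial modulo the \emph{trace-kernel ideal}
\[ J = \{ [(x_n)_n] \in \mathcal{M} : \|x_n\|_2 \rightarrow 0 \}, \]
where $\|\cdot\|_2$ is the normalized Hilbert--Schmidt norm. We will therefore take an approximate representation of the quotient group, reduce it modulo $J$, and look for a different lift to $\mathcal{M}$ which is faithful on the extension.

Two definitions are needed to state the lifting result. By a \emph{lift} of a homomorphism $\varphi : Q \rightarrow U(\mathcal{M})$ we mean a choice of contractions $\varphi_n(g) \in \mathbb{M}_{k(n)}$ representing $\varphi(g)$, with $\varphi_n(e) = 1$ and $\varphi_n(g^{-1}) = \varphi_n(g)^*$. Lifts always exist. All maps on a group are extended linearly to its group algebra.

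\begin{definition}\label{defn:Absorbing}
Let $G$ and $Q$ be countable groups.
\begin{enumerate}
\item A homomorphism $\varphi : Q \rightarrow U(\mathcal{M})$ is \emph{absorbing} if for some (equivalently, every) lift $(\varphi_n)_n$ there are vectors $\xi_n^i \in \mathbb{C}^{k(n)}$, $i, n \geq 1$, such that
\[ \lim_{n \rightarrow \infty} \langle \varphi_n(g) \xi_n^i, \xi_n^j \rangle = \delta_{i,j}\,\delta_{g,e} \qquad (g \in Q,\ i, j \geq 1). \]
\item An abelian normal subgroup $N$ of $G$ is \emph{bounded} if the homomorphisms $N \rightarrow \mathbb{R}$ which are bounded on each $G$-conjugacy class in $N$ separate the points of $N$.
\end{enumerate}
\end{definition}

A torsion-free central subgroup is bounded, since it embeds in a rational vector space. An abelian normal subgroup is also bounded if it is a submodule of a permutation module $\mathbb{Z}[X]$, as one sees from the coordinate functionals. We write $x \mapsto \bar{x}$ for the quotient map $\mathbb{C}[G] \rightarrow \mathbb{C}[G/N]$.

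\begin{theorem}\label{thm:Lifting}
Let $N$ be a bounded abelian normal subgroup of a countable group $G$ such that $Q = G/N$ is exact, and let $\varphi : Q \rightarrow U(\mathcal{M})$ be absorbing. Let $A$ be the completion of $\mathbb{C}[G]$ in the norm
\[ \|x\|_A = \max \{ \|\lambda_G(x)\|, \|\varphi(\bar{x})\| \}. \]
Then there is a unital $*$-homomorphism $\psi : A \rightarrow \mathcal{M}$ such that
\[ \psi(x) - \varphi(\bar{x}) \in J \quad \text{and} \quad \|\psi(x)\| \geq \|\lambda_G(x)\| \qquad (x \in \mathbb{C}[G]). \]
If the inclusion $\mathrm{C}^*(\varphi(Q)) \subseteq \mathcal{M}$ has a unital, completely positive lift, then $\psi$ can be chosen to have one.
\end{theorem}

For example, the regular representations of the finite groups $\Sp_{2d}(\mathbb{Z}/n)$ become a faithful approximate representation of $\Gamma_d$ after perturbations which tend to zero in $\|\cdot\|_2$. The three conclusions of Theorem \ref{thm:Main} will be deduced for every bounded abelian normal subgroup.

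To prove Theorem \ref{thm:Lifting}, we join $\lambda_G$ to a multiple of $\lambda_Q$ by a finite chain of induced representations, each approximately contained in the next. Finite-dimensional pieces of these representations are glued together with an error that is independent of the length of the chain. The last piece belongs to a multiple of $\lambda_Q$ and is absorbed by $\varphi_n$.

Several ingredients have appeared elsewhere. The gluing is a one-sided form of Voiculescu's proof that quasidiagonality is homotopy invariant \cite{Voiculescu}; homotopy methods for the MF property have been developed by Shulman \cite{ShulmanHomotopy}. Dadarlat and Pennig used the connectedness of the dual of a torsion-free central subgroup to prove connectivity for central extensions of amenable groups \cite{DP}. To our recollection, Carri\'on has also observed that quasidiagonality spreads from one fibre of an exact continuous field over a connected space. These results do not apply to $\mathrm{C}^*_r(\Gamma_d)$, which is not quasidiagonal. Inserting a compact perturbation of the regular representation into a quasidiagonal one is a device used in \cite{Dadarlat}, and lifting through the trace-kernel ideal by absorption is a technique of Schafhauser \cite{Schafhauser}. The absorption needed here is elementary, and no K-theory is involved.

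Section \ref{sec:Gluing} contains the gluing result. The chain of induced representations is built in Section \ref{sec:Chain}, which is the only place where exactness and boundedness are used. Section \ref{sec:Absorbing} deals with absorbing homomorphisms, and the main results are proved in Section \ref{sec:Proofs}.

\section{A Gluing Result}\label{sec:Gluing}

Representations of groups are unitary and act on separable Hilbert spaces. For representations $\pi$ and $\pi'$ of $G$, a finite set $F \subseteq G$, and $\delta > 0$, write $\pi \prec_{F, \delta} \pi'$ if there is an isometry $V$ between the underlying spaces with
\[ \|\pi'(g) V - V \pi(g)\| \leq \delta \qquad (g \in F). \]
The projection $WW^*$ below is the tridiagonal projection of \cite{Voiculescu}.

\begin{proposition}\label{prop:Gluing}
Let $F = F^{-1} \subseteq G$ be finite, let $\delta > 0$, and let
\[ \pi_0 \prec_{F, \delta} \pi_1 \prec_{F, \delta} \cdots \prec_{F, \delta} \pi_m \]
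be representations of $G$ on $H_0, \ldots, H_m$. For each finite-dimensional subspace $L \subseteq H_0$, there is a finite-dimensional subspace $M \subseteq H_m$ with the following property.

Suppose $K$ is a Hilbert space, $\sigma : F \rightarrow B(K)$ satisfies $\sigma(g^{-1}) = \sigma(g)^*$, and $V : H_m \rightarrow K$ is a contraction which is isometric on $M$ and satisfies
\[ \|(\sigma(g) V - V \pi_m(g))|_M\| \leq \delta \qquad (g \in F). \]
Then there is an isometry $W : K \rightarrow H_0 \oplus \cdots \oplus H_m \oplus K$ such that
\begin{enumerate}
\item $W\xi = 0 \oplus \cdots \oplus 0 \oplus \xi$ for all $\xi \perp VM$,
\item the range of $W$ contains $L \oplus 0 \oplus \cdots \oplus 0$, and
\item $\|[WW^*, \pi_0(g) \oplus \cdots \oplus \pi_m(g) \oplus \sigma(g)]\| \leq 8\delta$ for all $g \in F$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0 \leq j < m$, let $V_j : H_j \rightarrow H_{j+1}$ be an isometry witnessing $\pi_j \prec_{F, \delta} \pi_{j+1}$. Recursively choose finite rank positive contractions $e_j \in B(H_j)$, $0 \leq j \leq m$, with ranges $M_j$, such that $e_0$ is the identity on $L$, $e_{j+1}$ is the identity on $V_j M_j$, and, with $b_j = (e_j - e_j^2)^{1/2}$,
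\[ \|[\pi_j(g), e_j]\| \leq \delta \quad \text{and} \quad \|[\pi_j(g), b_j]\| \leq \delta \qquad (g \in F). \]
This is possible because the finite rank projections whose ranges contain a given finite-dimensional subspace form an approximate unit for the compact operators, and its convex hull contains a quasicentral approximate unit \cite{Arveson}. Put $M = M_m$.

Given $K$, $\sigma$, and $V$, set $H_{m+1} = M_{m+1} = K$, $\pi_{m+1} = \sigma$, $V_m = V$, and $e_{m+1} = 1$. Let $\iota_j : M_j \rightarrow K$ be the isometry $V_m \cdots V_j|_{M_j}$, with $\iota_{m+1} = 1$, and define $\tilde{e}_j = \iota_j e_j \iota_j^*$ and $\tilde{e}_{-1} = 0$. Then $\tilde{e}_i \tilde{e}_j = \tilde{e}_j$ for $i > j$. Hence the $\tilde{e}_j$ commute and increase to $\tilde{e}_{m+1} = 1$. The operator $d_j = (\tilde{e}_j - \tilde{e}_{j-1})^{1/2}$ has range in $\iota_j M_j$, so
\[ W\xi = \bigoplus_{j=0}^{m+1} \iota_j^* d_j \xi \]
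defines an isometry. If $\xi \perp VM$, then $\tilde{e}_j \xi = 0$ for $j \leq m$, which gives (1). If $\xi \in L$, then $\tilde{e}_j \iota_0 \xi = \iota_0 \xi$ for all $j \geq 0$, so $W \iota_0 \xi = \xi \oplus 0 \oplus \cdots \oplus 0$. This gives (2).

A character of $\mathrm{C}^*(\tilde{e}_0, \ldots, \tilde{e}_{m+1})$ which is non-zero on $\tilde{e}_j$ takes the value $1$ on $\tilde{e}_i$ for all $i > j$. It follows that $d_i d_j = 0$ for $|i - j| \geq 2$ and that $d_{j+1} d_j = (\tilde{e}_j - \tilde{e}_j^2)^{1/2}$. Thus $P = WW^*$ is tridiagonal, with entries
\[ P_{j,j} = e_j - V_{j-1} e_{j-1} V_{j-1}^*, \qquad P_{j+1,j} = V_j b_j = P_{j,j+1}^*, \]
where the second term of $P_{0,0}$ is omitted.

Let $0 \leq j \leq m$, $g \in F$, and $a \in \{e_j, b_j\}$. As $a$ is a contraction with range in $M_j$,
\begin{equation}\label{eqn:TwoDelta}
\begin{split}
&\|\pi_{j+1}(g) V_j a - V_j a \pi_j(g)\| \\
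&\qquad \leq \|(\pi_{j+1}(g) V_j - V_j \pi_j(g)) a\| + \|[\pi_j(g), a]\| \leq 2\delta.
\end{split}
\end{equation}
Taking adjoints in the hypothesis for $g^{-1}$ gives
\[ \|e_j(\pi_j(g) V_j^* - V_j^* \pi_{j+1}(g))\| \leq \delta. \]
Together with \eqref{eqn:TwoDelta}, this shows $\|[\pi_{j+1}(g), V_j e_j V_j^*]\| \leq 3\delta$. So the commutator in (3) is tridiagonal, its diagonal entries have norm at most $4\delta$, and, by \eqref{eqn:TwoDelta} for $g$ and $g^{-1}$, its other entries have norm at most $2\delta$. Adding the norms of the three diagonals proves (3).
\end{proof}

\section{A Chain of Induced Representations}\label{sec:Chain}

In this section, $N$ is an abelian normal subgroup of a countable group $G$, and $Q = G/N$. Fix a lift $\tilde{x} \in G$ of each $x \in Q$. The group $Q$ acts on the compact metrizable group $\widehat{N}$ by
\[ (x \cdot \chi)(a) = \chi(\tilde{x}^{-1} a \tilde{x}) \qquad (a \in N). \]

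For $\chi \in \widehat{N}$, let $H_\chi$ be the space of the induced representation $\Ind_N^G \chi$, and write the action of $G$ on it as $g\xi$. There is a unit vector $\xi_\chi \in H_\chi$ such that $a \xi_\chi = \chi(a) \xi_\chi$ for $a \in N$ and $(\tilde{x} \xi_\chi)_{x \in Q}$ is an orthonormal basis. We call $\mathbb{C} \tilde{x} \xi_\chi$ the \emph{line over} $x$. The group $N$ acts on this line by the character $x \cdot \chi$.

For each non-empty closed set $X \subseteq \widehat{N}$, fix a countable dense subset $D_X$, and let $\pi_X$ be the countably infinite multiple of $\bigoplus_{\chi \in D_X} \Ind_N^G \chi$. Induction preserves weak containment \cite[Appendix F]{BHV}, and $\Ind_N^G \lambda_N = \lambda_G$. Hence every $\pi_X$ is weakly contained in $\lambda_G$, and $\pi_{\widehat{N}}$ is weakly equivalent to $\lambda_G$. At the other extreme, $\pi_{\{1\}}$ is the infinite multiple $\lambda_Q^\infty$ of $\lambda_Q$, acting on $\ell^2(Q \times \mathbb{N})$ and regarded as a representation of $G$.

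We use exactness in the following form (see \cite{Ozawa} and \cite[Theorem 5.1.6]{BO}). If $Q$ is exact, then for every finite set $F \subseteq Q$ and $\varepsilon > 0$, there are a finite set $S \subseteq Q$ and unit vectors $\zeta_x \in \ell^2(Q)$, $x \in Q$, such that
\begin{equation}\label{eqn:PropertyA}
\zeta_x(y) = 0 \text{ unless } x \in Sy, \qquad \|\zeta_{gx} - \zeta_x\| \leq \varepsilon \quad (g \in F,\ x \in Q).
\end{equation}

\begin{lemma}\label{lem:Step}
Suppose $Q$ is exact. For every finite set $F \subseteq G$ and $\delta > 0$, there is an open neighbourhood $U$ of $1$ in $\widehat{N}$ with the following property. If $X, Y \subseteq \widehat{N}$ are non-empty and closed, $X$ is $Q$-invariant, and $X \subseteq YU$, then $\pi_X \prec_{F, \delta} \pi_Y$.
\end{lemma}

\begin{proof}
Choose $S$ and $(\zeta_x)_x$ as in \eqref{eqn:PropertyA} for the image of $F$ in $Q$ and $\varepsilon = \delta/2$. The set
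\[ E = \{ \tilde{t}^{-1} g \tilde{s} : g \in F,\ s, t \in S,\ \bar{g} s = t \} \]
is a finite subset of $N$. Define
\[ U = \{ \chi \in \widehat{N} : |\chi(a) - 1| < \delta/2 \text{ for all } a \in E \}. \]
Let $X$ and $Y$ be as in the statement. Since $\pi_Y$ has infinite multiplicity, it suffices to show $\Ind_N^G \chi \prec_{F, \delta} \pi_Y$ for each $\chi \in X$.

As $U$ is open, $YU = D_Y U$. So for each $y \in Q$, there is $\omega_y \in D_Y$ with
\begin{equation}\label{eqn:Close}
|(y \cdot \chi)(a) - \omega_y(a)| < \delta/2 \qquad (a \in E).
\end{equation}
Define $V_y : H_\chi \rightarrow H_{\omega_y}$ to be zero on the lines over $Q \setminus Sy$, and put
\[ V_y(\tilde{s} \tilde{y} \xi_\chi) = \zeta_{sy}(y)\, \tilde{s} \xi_{\omega_y} \qquad (s \in S). \]
Then $V_y$ maps the line over $x$ into the line over $xy^{-1}$ and multiplies norms there by $|\zeta_x(y)|$. Hence $\sum_y V_y^* V_y = 1$, and $V\xi = (V_y \xi)_y$ defines an isometry $H_\chi \rightarrow \bigoplus_{y \in Q} H_{\omega_y}$. The representation on the target is a subrepresentation of $\pi_Y$.

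Fix $g \in F$ and a unit vector $\eta$ in the line over $x$. We claim that
\begin{equation}\label{eqn:Component}
\|g V_y \eta - V_y g \eta\| \leq |\zeta_x(y) - \zeta_{\bar{g}x}(y)| + \tfrac{\delta}{2} |\zeta_x(y)| \qquad (y \in Q).
\end{equation}
If $x \notin Sy$ or $\bar{g}x \notin Sy$, then one of $\zeta_x(y)$ and $\zeta_{\bar{g}x}(y)$ is zero, and the left side equals $|\zeta_x(y) - \zeta_{\bar{g}x}(y)|$. Otherwise, write $x = sy$ and $\bar{g}s = t$ with $s, t \in S$, so that $g\tilde{s} = \tilde{t}a$ with $a \in E$. We may assume $\eta = \tilde{s}\tilde{y}\xi_\chi$, and then
\[ g V_y \eta = \zeta_x(y)\, \omega_y(a)\, \tilde{t} \xi_{\omega_y} \quad \text{and} \quad V_y g \eta = \zeta_{\bar{g}x}(y)\, (y \cdot \chi)(a)\, \tilde{t} \xi_{\omega_y}. \]
Now \eqref{eqn:Component} follows from \eqref{eqn:Close}.

Taking the $\ell^2$-norm over $y$ in \eqref{eqn:Component} gives $\|(gV - Vg)\eta\| \leq \delta$. The $y$th component of $(gV - Vg)\eta$ lies in the line over $\bar{g}xy^{-1}$, so $gV - Vg$ maps distinct lines to orthogonal subspaces. Therefore $\|gV - Vg\| \leq \delta$.
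\end{proof}

\begin{proposition}\label{prop:Chain}
Suppose $N$ is bounded and $Q$ is exact. For every finite set $F \subseteq G$ and $\delta > 0$, there are representations
\[ \pi_0 \prec_{F, \delta} \pi_1 \prec_{F, \delta} \cdots \prec_{F, \delta} \pi_m = \lambda_Q^\infty \]
of $G$, all weakly contained in $\lambda_G$, with $\pi_0$ weakly equivalent to $\lambda_G$.
\end{proposition}

\begin{proof}
Let $U$ be given by Lemma \ref{lem:Step}. Choose a finite set $E \subseteq N$ and $\varepsilon > 0$ such that $U$ contains every character which is within $\varepsilon$ of $1$ on $E$, and put
\[ C = \{ \chi \in \widehat{N} : |\chi(g a g^{-1}) - 1| \leq \varepsilon \text{ for all } g \in G,\ a \in E \}. \]
This is a closed, symmetric, $Q$-invariant subset of $U$ containing $1$. If a homomorphism $f : N \rightarrow \mathbb{R}$ is bounded on each conjugacy class, then $e^{itf} \in C$ for all sufficiently small $t$. As $N$ is bounded, $C$ separates the points of $N$. By Pontryagin duality, the subgroup $\bigcup_p C^p$ is dense in $\widehat{N}$. The increasing open sets $C^p U$ then cover $\widehat{N}$, so $C^p U = \widehat{N}$ for some $p$.

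Set $m = p + 1$, $X_0 = \widehat{N}$, and $X_j = C^{m-j}$ for $1 \leq j \leq m$, where $C^0 = \{1\}$. These sets are closed and invariant, and $X_j \subseteq X_{j+1} U$ for $j < m$. By Lemma \ref{lem:Step}, the representations $\pi_j = \pi_{X_j}$ are as required.
\end{proof}

\section{Absorbing Homomorphisms}\label{sec:Absorbing}

The first lemma supplies the contraction $V$ needed in Proposition \ref{prop:Gluing}.

\begin{lemma}\label{lem:Absorption}
Let $\varphi : Q \rightarrow U(\mathcal{M})$ be absorbing, with lift $(\varphi_n)_n$. Let $F \subseteq Q$ be finite, let $\delta > 0$, and let $M \subseteq \ell^2(Q \times \mathbb{N})$ be a finite-dimensional subspace. For all large $n$, there is a contraction $V_n : \ell^2(Q \times \mathbb{N}) \rightarrow \mathbb{C}^{k(n)}$ which is isometric on $M$ and satisfies
\[ \|(\varphi_n(g) V_n - V_n \lambda_Q^\infty(g))|_M\| \leq \delta \qquad (g \in F). \]
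In particular, $k(n) \rightarrow \infty$.
\end{lemma}

\begin{proof}
Write $\lambda = \lambda_Q^\infty$, and let $\xi_n^i$ be as in Definition \ref{defn:Absorbing}. On finitely supported vectors, define linear maps $T_n$ by $T_n \delta_{(x,i)} = \varphi_n(x) \xi_n^i$. For finitely supported $\alpha, \beta$ and $g \in Q$,
\begin{equation}\label{eqn:Tn}
\langle T_n \alpha, T_n \beta \rangle \rightarrow \langle \alpha, \beta \rangle \quad \text{and} \quad \|\varphi_n(g) T_n \alpha - T_n \lambda(g) \alpha\| \rightarrow 0.
\end{equation}

Let $M'$ be the span of $M$ and $\lambda(F)M$, and fix $0 < \eta < \min\{1, \delta/4\}$. Choose a projection $p$ onto finitely many coordinates with $\|(1 - p)|_{M'}\| \leq \eta$, and put $R_n = T_n p|_{M'}$. By \eqref{eqn:Tn}, $R_n^* R_n$ converges to an operator on $M'$ lying between $1 - \eta^2$ and $1$. Thus for large $n$, the map $V_n = R_n (R_n^* R_n)^{-1/2}$ is an isometry on $M'$, and $\limsup_n \|V_n - R_n\| \leq \eta$. Using \eqref{eqn:Tn} again, for $g \in F$,
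\[ \lim_{n \rightarrow \infty} \|(\varphi_n(g) R_n - R_n \lambda(g))|_M\| = \|(\lambda(g) p - p \lambda(g))|_M\| \leq 2\eta. \]
So the corresponding upper limit for $V_n$ is at most $4\eta < \delta$. Extend $V_n$ by zero on the orthogonal complement of $M'$.
\end{proof}

We next check that each hypothesis in Theorem \ref{thm:Main} yields an absorbing homomorphism. The arguments are the usual amplifications by direct sums and tensor powers. The dimensions $k(n)$ in \eqref{eqn:Corona} may change in the process.

\begin{proposition}\label{prop:Existence}
Let $Q$ be a countable group.
\begin{enumerate}
\item If $Q$ is MF, there is an absorbing homomorphism $\varphi : Q \rightarrow U(\mathcal{M})$.
\item If $Q$ is quasidiagonal, $\varphi$ can be chosen so that the inclusion of $\mathrm{C}^*(\varphi(Q))$ in $\mathcal{M}$ has a unital, completely positive lift.
\item If $\mathrm{C}^*_r(Q)$ is MF, $\varphi$ can be chosen so that $\|\varphi(x)\| = \|\lambda_Q(x)\|$ for all $x \in \mathbb{C}[Q]$.
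\end{enumerate}
\end{proposition}

\begin{proof}
Consider a homomorphism $\varphi : Q \rightarrow U(\mathcal{M})$ with lift $(\varphi_n)_n$ and a state $f$ on $\mathcal{M}$. For each $n$, $f$ defines a state on $\prod_{l \geq n} \mathbb{M}_{k(l)}$, and the states which depend on only finitely many coordinates are weak$^*$-dense in the state space of this algebra. Hence, after replacing $\varphi_n$ by a multiple of $\varphi_n \oplus \cdots \oplus \varphi_{l(n)}$ for suitable $l(n) \geq n$, there are unit vectors $\xi_n$ with
\begin{equation}\label{eqn:VectorState}
\langle \varphi_n(g) \xi_n, \xi_n \rangle \rightarrow f(\varphi(g)) \qquad (g \in Q).
\end{equation}
If the limit is $\delta_{g,e}$, then the maps $\varphi_n^{\oplus n}$ define an absorbing homomorphism: take $\xi_n^i$ to be $\xi_n$ in the $i$th summand for $i \leq n$, and zero for $i > n$. These replacements preserve the norms $\|\varphi(x)\|$ and the existence of a unital, completely positive lift of $\mathrm{C}^*(\varphi(Q))$.

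For (3), embed $\mathrm{C}^*_r(Q)$ unitally in $\mathcal{M}$ and let $f$ extend the canonical trace.

For (1), start with an injective $\varphi$ and a state $f$ which is faithful on the separable algebra $\mathrm{C}^*(\varphi(Q))$. For $g \neq e$ we have $f(\varphi(g)) \neq 1$, so
\[ h(g) = \tfrac12 \big(1 + f(\varphi(g))\big) \]
satisfies $|h(g)| < 1$. Arrange \eqref{eqn:VectorState}, and represent each $\varphi(g)$ by unitaries $u_n(g)$, with $u_n(e) = 1$. Passing to an $r$th tensor power multiplies $\|u_n(gg') - u_n(g)u_n(g')\|$ by at most $r$. So if $r(n) \rightarrow \infty$ slowly enough, the maps $(1 \oplus u_n)^{\otimes r(n)}$ define a homomorphism into an algebra of the form \eqref{eqn:Corona}. Their coefficients at the unit vectors $(2^{-1/2}(1 \oplus \xi_n))^{\otimes r(n)}$ converge to $\delta_{g,e}$, and the first paragraph applies.

For (2), let $u$ embed $Q$ in the unitary group of a separable quasidiagonal algebra $D$, and define $h$ as above from a faithful state on $D$. Let
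\[ B \subseteq \prod_{r \geq 1} (\mathbb{C} \oplus D)^{\otimes r} \]
be generated by the unitaries $v(g) = ((1 \oplus u(g))^{\otimes r})_r$. Quasidiagonality passes to minimal tensor products, direct products, and subalgebras \cite[Section 7.1]{BO}, so $B$ is quasidiagonal. For each $r$, there is a state on $B$ sending $v(g)$ to $h(g)^r$. These states converge to one sending $v(g)$ to $\delta_{g,e}$. Embed $B$ in $\mathcal{M}$ with a unital, completely positive lift, extend the limit state to $\mathcal{M}$, and apply the first paragraph.
\end{proof}

\section{The Proofs of Theorems \ref{thm:Main} and \ref{thm:Lifting}}\label{sec:Proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:Lifting}}]
Fix a lift $(\varphi_n)_n$ of $\varphi$. If $\mathrm{C}^*(\varphi(Q))$ has a unital, completely positive lift, use its restriction to $\varphi(Q)$. Choose increasing finite symmetric sets $F_r$ with union $G$, and increasing finite sets $\mathcal{X}_r$ with union $\mathbb{Q}(i)[G]$.

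Fix $r \geq 1$, and let $\pi_0, \ldots, \pi_m$ be given by Proposition \ref{prop:Chain} for $F_r$ and $\delta = 1/r$. Since $\pi_0$ is weakly equivalent to $\lambda_G$, for each $x \in \mathcal{X}_r$ there is a unit vector $\eta_x$ with $\|\pi_0(x) \eta_x\| \geq \|\lambda_G(x)\| - 1/r$. Let $L$ be spanned by the vectors $\eta_x$ and $\pi_0(x)\eta_x$, and let $M_r \subseteq \ell^2(Q \times \mathbb{N})$ be the subspace provided by Proposition \ref{prop:Gluing}. Note that $M_r$ does not depend on $n$.

By Lemma \ref{lem:Absorption}, there is an integer $n_r$ such that for $n \geq n_r$, we have $\dim M_r \leq k(n)/r$ and Proposition \ref{prop:Gluing} applies with $K = \mathbb{C}^{k(n)}$ and $\sigma(g) = \varphi_n(\bar{g})$. Let $W$ be the resulting isometry. For $x \in \mathbb{C}[G]$, define
\[ \Pi(x) = \pi_0(x) \oplus \cdots \oplus \pi_m(x) \oplus \varphi_n(\bar{x}), \qquad \psi_{r,n}(x) = W^* \Pi(x) W \in \mathbb{M}_{k(n)}. \]
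The map $\psi_{r,n}$ is unital, linear, and $*$-preserving. Each $\pi_j$ is weakly contained in $\lambda_G$, so
\begin{equation}\label{eqn:Upper}
\|\psi_{r,n}(x)\| \leq \max\{ \|\lambda_G(x)\|, \|\varphi_n(\bar{x})\| \} \qquad (x \in \mathbb{C}[G]).
\end{equation}
By Proposition \ref{prop:Gluing}(1), $W$ differs from the inclusion of the last summand by an operator of rank at most $\dim M_r$, and therefore
\begin{equation}\label{eqn:Rank}
\rank (\psi_{r,n}(x) - \varphi_n(\bar{x})) \leq 2k(n)/r \qquad (x \in \mathbb{C}[G]).
\end{equation}
By Proposition \ref{prop:Gluing}(2) and the choice of $L$,
\begin{equation}\label{eqn:Lower}
\|\psi_{r,n}(x)\| \geq \|\lambda_G(x)\| - 1/r \qquad (x \in \mathcal{X}_r).
\end{equation}
Finally, Proposition \ref{prop:Gluing}(3) gives $\|(1 - WW^*) \Pi(h) W\| \leq 8/r$ for $h \in F_r$. Hence for $g, h \in F_r$,
\begin{equation}\label{eqn:Mult}
\|\psi_{r,n}(gh) - \psi_{r,n}(g) \psi_{r,n}(h)\| \leq \|\varphi_n(\bar{g}\bar{h}) - \varphi_n(\bar{g}) \varphi_n(\bar{h})\| + 8/r.
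\end{equation}

We may assume $n_1 < n_2 < \cdots$. Put $\psi_n = \psi_{r,n}$ for $n_r \leq n < n_{r+1}$, and $\psi_n(x) = \varphi_n(\bar{x})$ for $n < n_1$. By \eqref{eqn:Upper} and \eqref{eqn:Mult}, the maps $\psi_n$ define a unital $*$-homomorphism $\mathbb{C}[G] \rightarrow \mathcal{M}$ which extends to $\psi : A \rightarrow \mathcal{M}$. A bounded sequence of matrices of rank $o(k(n))$ defines an element of $J$, so $\psi(x) - \varphi(\bar{x}) \in J$ by \eqref{eqn:Rank}. By \eqref{eqn:Lower}, $\|\psi(x)\| \geq \|\lambda_G(x)\|$ for $x \in \mathbb{Q}(i)[G]$, and hence for all $x \in \mathbb{C}[G]$.

The representations $\pi_j$ and the map $x \mapsto \varphi(\bar{x})$ all extend to $*$-homomorphisms on $A$. So if the $\varphi_n$ come from unital, completely positive maps on $\mathrm{C}^*(\varphi(Q))$, then each $\psi_n$ extends to a unital, completely positive map on $A$. These maps lift $\psi$.
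\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:Main}}]
We use only that $N = Z$ is a bounded abelian normal subgroup and that $Q = G/N$ is exact. In each case, take $\varphi$ from the corresponding part of Proposition \ref{prop:Existence}, and let $A$ and $\psi$ be given by Theorem \ref{thm:Lifting}.

For (1), if $g \neq e$, then $\|\psi(g) - 1\| \geq \|\lambda_G(g) - 1\| \geq \sqrt{2}$. So $G$ embeds in the unitary group of the MF algebra $\psi(A)$.

For (2), the $*$-homomorphism $x \mapsto \psi(x) \oplus \varphi(\bar{x})$ from $A$ to $\mathbb{M}_2(\mathcal{M})$ is isometric and has a unital, completely positive lift. Thus $A$ is quasidiagonal, and its unitary group contains $G$.

For (3), $\lambda_Q$ is weakly contained in $\lambda_G$, as observed in Section \ref{sec:Chain}. Hence $\|\varphi(\bar{x})\| = \|\lambda_Q(\bar{x})\| \leq \|\lambda_G(x)\|$ for all $x \in \mathbb{C}[G]$. It follows that $A = \mathrm{C}^*_r(G)$ and that $\psi$ is isometric.
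\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:Lie}}]
Let $Q$ be a countable linear group. Then $Q$ is exact by a theorem of Guentner, Higson, and Weinberger \cite{GHW}. If $Q$ is finitely generated, it is residually finite by Malcev's theorem, so it embeds in the unitary group of a product of matrix algebras and is quasidiagonal. In general, $Q$ is MF. Indeed, exhaust $Q$ by finite sets $E_n \ni e$, choose a finite quotient of $\langle E_n \rangle$ which is injective on $E_n$, and extend its regular representation to a map on $Q$ by the value $1$. These maps define an injective homomorphism $Q \rightarrow U(\mathcal{M})$.

Theorem \ref{thm:Main}(2), applied to $\mathbb{Z} \subseteq \Gamma_d$, now shows that $\Gamma_d$ is quasidiagonal.

Let $\Gamma$ be a countable subgroup of a connected Lie group $L$. Let $Z$ be its intersection with the centre of $L$, and let $T$ be the torsion subgroup of $Z$. The centre of $L$ is the kernel of the adjoint representation, so $\Gamma/T$ is a central extension of the linear group $\Ad(\Gamma)$ by the torsion-free group $Z/T$. By Theorem \ref{thm:Main}, $\Gamma/T$ is MF, and it is quasidiagonal if $\Gamma$ is finitely generated. If $\Gamma$ is torsion-free, then $T$ is trivial. If $\Gamma$ is discrete, then $Z$ is a quotient of the finitely generated abelian group $\pi_1(L/Z)$, so $T$ is finite.
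\end{proof}

\end{document}
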